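\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\CC{\mathcal C}
\def\FF{\mathcal F}
\def\WW{\mathcal W}
\def\<{\langle}
\def\>{\rangle}
\def\lx{\lessapprox}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The infimum convolution conjecture]{The optimal transportation inequality for log-concave measures, up to a power of $\log\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lata\l a and Wojtaszczyk conjectured that every symmetric log-concave measure on $\R^n$ satisfies a Talagrand inequality whose cost is its own Cram\'er transform, dilated by a universal constant. We prove this with a power of $\log\log n$ in place of the constant. Up to that factor, for any log-concave measure and any norm, Lipschitz functions concentrate as well as linear ones. The main step is a dimension free inequality whose constant is only polylogarithmic in the Bakry--\'Emery curvature bound.
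\end{abstract}

\maketitle

\section{\bf Introduction and main results.}

A transportation inequality bounds the cost of moving a measure $\mu$ onto another one by their relative entropy. Talagrand \cite{Ta} found two basic instances: the quadratic cost for the Gaussian measure, and a quadratic-linear cost for products of exponential laws. Much work has since been spent on deciding which measures admit a prescribed cost; for the quadratic one, see the Lyapunov criterion of Cattiaux, Guillin and Wu \cite{CGW}. Such criteria rely on local estimates, and their constants may grow quickly with the dimension. For log-concave measures one expects much more: the best cost should be readable on linear functions, uniformly in the dimension.

Let $X$ have a log-concave law $\mu=e^{-V}dx$ on $\R^n$. Put $\Lambda_\mu(\theta)=\log\E e^{\<\theta,X\>}$, and let $\Lambda_\mu^*$ be its Legendre transform. For $p\ge2$ set
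$$\|\theta\|_{\mu,p}=\big(\E|\<\theta,X-\E X\>|^p\big)^{1/p}.$$
This is the support function of the centroid body $Z_p(\mu)$. For a symmetric convex body $Z$ with gauge $|\cdot|_Z$, let $\WW_Z(\nu,\mu)$ be the infimum of $\E|X'-X|_Z$ over all couplings of $\nu$ and $\mu$. Relative entropy is denoted by $H$ and mutual information by $I$.

The infimum convolution conjecture of Lata\l a and Wojtaszczyk \cite{LW} asserts that, for symmetric $\mu$, Maurey's property $(\tau)$ \cite{Ma} holds with the cost $\Lambda_\mu^*(\cdot/\kappa)$ and a universal $\kappa$. In transport form (see \cite{GL}) it reads
\begin{equation}\label{IC}
\inf_{X_0\sim\nu_0,\,X_1\sim\nu_1}\E\,\Lambda_\mu^*\Big(\frac{X_1-X_0}{\kappa}\Big)\le H(\nu_0|\mu)+H(\nu_1|\mu)\qquad\text{for all }\nu_0,\nu_1 .
\end{equation}
Up to dilation, no larger convex cost is possible. The conjecture is proved in \cite{LW} for product measures and $\ell_r^n$ balls. For general measures, Lata\l a and Nayar \cite{LN} obtained its concentration form with a constant of order $n^{5/12}$.

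Three of its consequences were open problems in their own right and have just been settled. They are the comparison of weak and strong moments (Zhang \cite{Zh}), the logarithmic Sobolev inequality for subgaussian log-concave measures \cite{OAI}, and the conjecture of Kannan, Lov\'asz and Simonovits, which we shall use.

\begin{theorem}[\cite{BKL,SZ}; see also \cite{Mi}]\label{KLS}
The Poincar\'e constant of a log-concave measure $\mu$ is at most $C\|\Cov\mu\|_{op}$.
\end{theorem}

Here and below $C,c$ are positive universal constants, whose values may change. These three results concern either the Euclidean metric or the order of magnitude of a norm. Our main result covers every norm and every Lipschitz function.

\begin{theorem}\label{main}
Let $\kappa_n=C(\log\log(100n))^{C}$ and let $\mu$ be log-concave on $\R^n$.\\
1) For all $p\ge2$ and all $\nu$,
\begin{equation}\label{WZ}
\WW_{Z_p(\mu)}(\nu,\mu)\le\kappa_n\big(1+H(\nu|\mu)/p\big).
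\end{equation}
2) If $\mu$ is symmetric, then \eqref{IC} holds with $\kappa=C\kappa_n$.
\end{theorem}

It rests on the following dimension free statement. Write $\Psi_\mu(\theta)=\Lambda_\mu(\theta)+\Lambda_\mu(-\theta)$.

\begin{theorem}\label{curv}
Let $R\ge C$ and let $\rho=e^{-V}dx$, where $V-|x|^2/(2R^2)$ is convex and $\frac12 Id\le\Cov\rho\le2\,Id$. Let $p>0$ and let $f$ be a $C^1$ function such that $\Psi_\rho(\nabla f)+|\nabla f|^2/(2R^2)\le p$ everywhere. If $H(\nu|\rho)\le p$, then
$$\Big|\int f\,d\nu-\int f\,d\rho\Big|\le(\log R)^C\,p .$$
\end{theorem}

\begin{remark}
\begin{enumerate}
\item We do not obtain a bounded $\kappa_n$, so the conjecture itself remains open. No attempt is made to optimize the exponent.
\item A log-concave measure has rare regions where it is much wider than usual, and $\nabla f(x)$ may point along the directions which are wide at $x$. To remove this correlation we add an independent noise containing a copy of $X$, and we exchange the two copies while keeping the sum fixed. The displacement is then controlled by the convexity of the noise, which is almost independent of $\nabla f$. The idea of exploiting the symmetry of a sum comes from the maximal correlation theorem of Dembo, Kagan and Shepp \cite{DKS}.
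\end{enumerate}
\end{remark}

Section 2 draws the consequences of Theorem \ref{main}(1), including part 2). Theorem \ref{curv} is proved in Section 3 and Theorem \ref{main}(1) in Section 4.

\section{Corollaries and examples}

\subsection*{Two standard tools}
Borell's lemma gives $\|\theta\|_{\mu,q}\le C(q/p)\|\theta\|_{\mu,p}$ for $q\ge p$. This yields the first of the following two bounds, and the second is elementary:
\begin{equation}\label{borell}
\|\theta\|_{\mu,p}\le1\ \Rightarrow\ \log\E e^{cp|\<\theta,X-\E X\>|}\le p,\qquad\quad \|\theta\|_{\mu,p}\le C(p+\Psi_\mu(\theta)).
\end{equation}

Next, let $(X_0,X_1)$ be Brenier's coupling of $\nu_0,\nu_1$, and let $\nu_s$ be the law of $X_s=(1-s)X_0+sX_1$. Displacement convexity \cite{Mc} says that
\begin{equation}\label{DC}
H(\nu_s|\mu)+\E\big[(1-s)V(X_0)+sV(X_1)-V(X_s)\big]\le(1-s)H(\nu_0|\mu)+sH(\nu_1|\mu).
\end{equation}
The same holds for the optimal coupling of any smooth uniformly convex cost of $X_1-X_0$ \cite{CGH}. It also holds for such a coupling conditioned on an event, since it stays optimal. Approximating a norm by such costs, we get couplings which are as close as we wish to optimal for $\WW_Z$ and satisfy \eqref{DC}.

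\subsection*{Concentration in an arbitrary norm}

\begin{lemma}\label{equiv}
For a given $\mu$, the following assertions, each made for all $p\ge2$, are equivalent up to a universal factor in $K$. Here $f$ ranges over the functions of $\mu$-mean zero which are $1$-Lipschitz for $|\cdot|_{Z_p(\mu)}$:
$$\text{\rm(a) }\mu(f>K)\le e^{-p};\qquad\text{\rm(b) }\|f\|_{L^p(\mu)}\le K;\qquad\text{\rm(c) \eqref{WZ} holds with constant }K.$$
\end{lemma}

\begin{proof}
By Borell's lemma, (a) at level $q\ge p$ gives $\mu(|f|>CKq/p)\le2e^{-q}$. So $\log\int e^{cp|f|/K}d\mu\le p$. This gives (b), and it gives (c) by Kantorovich duality and the entropy inequality. Markov's inequality leads from (b) to (a). The choice $\nu=\mu(\cdot|f>t)$ leads from (c) to (a).
\end{proof}

\begin{corollary}\label{cor1}
Let $X\sim\mu$ be log-concave on $\R^n$, and let $f$ be $1$-Lipschitz for a norm with dual norm $\|\cdot\|_*$. Then for $p\ge2$
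$$\|f(X)-\E f(X)\|_p\le C\kappa_n\sup_{\|\theta\|_*\le1}\|\<\theta,X-\E X\>\|_p .$$
In particular, if $\Lambda_\mu(\theta)\le\sigma^2\|\theta\|_*^2$ for all $\theta$, then $W_1(\nu,\mu)\le C\kappa_n\sigma\sqrt{H(\nu|\mu)}$ in that norm.
\end{corollary}

This is Lemma \ref{equiv}(b), followed by the criterion of Bobkov and G\"otze \cite{BG}.

\begin{corollary}\label{cor2}
For every Borel set $A$ and $p\ge2$,
$$\mu\big(A+C\kappa_nZ_p(\mu)\big)\ge\min\{2/3,\ e^p\mu(A)\}.$$
\end{corollary}

\begin{proof}
Let $\mu(A)=e^{-q}$. If $q\le2p$, apply \eqref{WZ} to $\mu(\cdot|A)$ and use Markov's inequality. Otherwise, take a coupling of $\nu_0=\mu(\cdot|A)$ and $\nu_1=\mu$ as above, almost optimal for $\WW_{Z_q}$. Condition it on $\{X_1-X_0\in5\kappa_nZ_q\}$, which has probability at least $1/2$. By \eqref{DC}, the interpolant at time $s=2p/q$ has entropy at most $q-2p+\log2$. It is carried by $A+5s\kappa_nZ_q\subset A+C\kappa_nZ_p$, so this set has measure at least $e^{p-q}$.
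\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
We may take $\mu$ isotropic. Applying Corollary \ref{cor2} to a complement gives $1-\mu(A+\beta Z_p)\le e^{-p}(1-\mu(A))$ whenever $\mu(A)\ge1/2$ and $p\ge2$, with $\beta=C\kappa_n$. By \cite[Section 3]{LW}, for a symmetric isotropic log-concave measure this property and a Cheeger constant at least $1/\beta$ imply \eqref{IC} with $\kappa=C\beta$. The Cheeger bound is an equivalent form of Theorem \ref{KLS}.
\end{proof}

\begin{example}
Up to constants, $Z_p$ is $\sqrt pB_2^n$ for the Gaussian measure, $\sqrt pB_2^n+pB_1^n$ for the exponential product, and $\sqrt pB_2^n\cap B_\infty^n$ for the cube. Thus \eqref{WZ} accounts at once for the directions which are heavier and for those which are lighter than Gaussian. Linear functions show that, for every measure and every norm, the first bound in Corollary \ref{cor1} is sharp up to the factor $C\kappa_n$.
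\end{example}

\section{Proof of Theorem \ref{curv}}

\subsection{Several lemmas}
Put $\ell=\log R$, and write $A\lx B$ for $A\le\ell^CB$. The letters $G,G',\Gamma$ denote standard Gaussian vectors. For a vector field, $\nabla z$ is the Jacobian matrix, and $|A|$ is the Hilbert--Schmidt norm of a matrix.

Call a random vector $X$ \emph{regular} if its density is $e^{-V}$, with $V$ smooth and $\nabla^2V$ bounded above and below by positive constants. Regularity is preserved by independent sums. By Caffarelli's theorem \cite{Ca}, Brenier maps between regular laws are smooth and bi-Lipschitz. Set
$$D_V(y,x)=V(y)-V(x)-\<\nabla V(x),y-x\>,\qquad \CC_X(z)=\E\,D_V(X+z,X).$$
Here $z$ is a square integrable function of $X$ and of other variables independent of $X$, called \emph{parameters}. The symbol $\E_X$ means integration in $X$ only. The cost $\CC_X$ is convex, and it decreases when parameters are averaged out. For a constant $z$ it equals
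$$h_X(z):=H(X+z\,|\,X),$$
and $h_X\ge\Lambda_X^*$ when $X$ is centered. Finally let $J(A)=\tr A-\log|\det(Id+A)|$.

\begin{lemma}\label{split}
Let $X,X'$ be independent and regular, with potentials $V,V'$, and let $U$ be the potential of $X+X'$. Fix $w,z$, and let $x\mapsto x+v(x)$ be a smooth bi-Lipschitz bijection. Then, with $v=v(X)$,
\begin{equation}\label{fibre}
D_U(w+z,w)\le\E\big[D_V(X+v,X)+D_{V'}(X'+z-v,X')+J(\nabla v)\,\big|\,X+X'=w\big].
\end{equation}
Equality holds if the map sends the law of $X$ given $X+X'=w$ to its law given $X+X'=w+z$. Consequently, if $z$ is a function of $X+X'$ and of parameters, then:
\begin{enumerate}
\item[(i)] $z=v+v'$ with $\CC_X(v)+\CC_{X'}(v')\le\CC_{X+X'}(z)$;
\item[(ii)] $\CC_{X+X'}(z)\le\E h_X(a)+\CC_{X'}(z-a)$ for any $a$ depending only on the parameters.
\end{enumerate}
\end{lemma}

\begin{proof}
Change variables in the integral defining $e^{-U(w+z)}$ and apply Jensen's inequality, which is an equality for a transport map. Given $X+X'=w$, the linear terms are computed from $\E\nabla V'(X')=\nabla U(w)$ and $\E\<\nabla V(X)-\nabla V'(X'),v\>=\E\tr\nabla v$. For (i) take the Brenier map, for which $J\ge0$. For (ii) take $v=a$.
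\end{proof}

The same computation shows that if such a map $x+u(x)$ sends $e^{-V}$ to $\nu$, then
\begin{equation}\label{breg}
H(\nu|e^{-V})=\CC_X(u)+\E J(\nabla u).
\end{equation}
For arbitrary $\nu$ the Brenier map still satisfies $\CC_X(u)\le H(\nu|e^{-V})$, see \cite{CE}.

Let $\beta$ be the law of $X_1-X_2+G/R$, with $X_1,X_2\sim\rho$ and all three independent. It is symmetric and regular, the Hessian of its potential lies between $1/(3R^2)$ and $R^2$, and $Id\le\Cov\beta\le5\,Id$. Write $\Lambda=\Lambda_\beta$, so that the hypothesis on $f$ reads $\Lambda(\nabla f)\le p$. On random vectors define the norms
$$\|z\|=\inf\{t>0:\E\Lambda^*(z/t)\le p\},\qquad\|\theta\|_*=\inf\{t>0:\E\Lambda(\theta/t)\le p\}.$$
Both are within a factor $R^2$ of $p^{-1/2}\|\cdot\|_{L^2}$, and both decrease under conditional expectation. Orlicz duality reads
$$p\|z\|\le\sup_{\|\theta\|_*\le1}\E\<\theta,z\>\le2p\|z\|.$$
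For a random matrix $A$ put $\gamma(A)=\|AG\|$, with $G$ independent of $A$. The next lemma holds for every $p>0$, and parameters are allowed throughout.

\begin{lemma}\label{tools}
Let $\xi$ be a centered log-concave vector, of any dimension, with $\Cov\xi\le s^2Id$.
\begin{enumerate}
\item[(a)] $\gamma(\E_G[z\otimes G])\le C\ell\|z\|$.
\item[(b)] $\|z-\E_\xi z\|\le C\ell s\,\gamma(\nabla_\xi z)$ for $z$ smooth in $\xi$.
\item[(c)] $\gamma(\E_\xi[z\otimes\xi])\le C\ell^2s\|z\|$.
\item[(d)] If $\|A\|_{op}\le1$ and $\E|A|^2\le p$, then $\gamma(A)\le C\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is Pisier's $K$-convexity argument \cite{Pi}. By Bernstein's inequality and duality there is a signed measure $\lambda$ on $[-\frac12,\frac12]$, of total variation at most $Cm$, with $\int r^kd\lambda=1_{k=1}$ for $0\le k\le m$. The Mehler operators $T_r$ contract $\|\cdot\|$. In $L^2$, the operator $\int T_r\,d\lambda$ is within $Cm2^{-m}$ of the projection on the first chaos. Take $m=\lceil C\ell\rceil$.

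(b) Let $Y=\xi+sG$ and $Pg=\E[\E(g|Y)|\xi]$. The conditional laws of $\xi$ given $Y$ have curvature at least $s^{-2}$, so that $|\nabla\E(g|Y)|^2\le s^{-2}\Var(g|Y)$. Theorem \ref{KLS}, applied to $Y$, gives
\begin{equation}\label{gap}
\Var g(\xi)\le C\,\E\Var(g(\xi)|Y).
\end{equation}
Hence $P$ has norm at most $1-c$ on centered functions in $L^2$. By Caffarelli's theorem each conditional law is an $s$-Lipschitz image of the Gaussian measure. The Maurey--Pisier inequality \cite{Pi} therefore gives $\|z-Pz\|\le\frac\pi2s\,\gamma(\nabla z)$. It follows that
$$\|z-\E_\xi z\|\le m\|z-Pz\|+R^4(1-c)^m\|z-\E_\xi z\|,$$
and we take $m=\lceil C\ell\rceil$.

(c) Parts (a) and (b) hold equally for $\|\cdot\|_*$. Let $B=\E_\xi[z\otimes\xi]$. Let $\theta$ be a function of $G$ and the parameters with $\|\theta\|_*\le1$, and put $T=\E_G[\theta\otimes G]$. Then $\E\<BG,\theta\>=\E\<z,T\xi\>$ and $\|T\xi\|_*\le C\ell s\|TG\|_*\le C\ell^2s$.

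(d) Let $X\sim\beta$ and $W=X+G'$. Write $X=F_W(\Gamma)$, where $F_w$ is the Brenier map from the Gaussian measure to the law of $X$ given $W=w$. As $0\le\nabla F_w\le Id$, the Gaussian Poincar\'e inequality and \eqref{gap} give
$$E:=\E\nabla F_W\ge\E(\nabla F_W)^2\ge\E\Cov(X|W)\ge c\,Id.$$
For $\|A\|_{op}\le\frac12$, realize $\Gamma$ as $AG$ plus an independent Gaussian vector, and let $z=\E[X|G,A]$. Then $\E\Lambda^*(z)\le I(\Gamma;G|A)\le\E|A|^2$ and $\E_G[z\otimes G]=EA$. By (a), $\gamma(EA)\le C\ell$. Now replace $A$ by $cE^{-1}A$.
\end{proof}

\subsection{Two auxiliary noises}
The first noise is not much larger than $\beta$, and it can be translated cheaply.

\begin{proposition}\label{Q}
There is a symmetric regular $Q$, whose potential has Hessian between $R^{-3}$ and $R^2$, such that $\Lambda_Q(\theta)\le\Lambda(\ell^C\theta)$ and $h_Q(z)\le\Lambda^*(\ell^Cz)$ for all $\theta,z$.
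\end{proposition}

\begin{proof}
\emph{Step 1: a variational problem.} Let $X\sim\beta$ and $W=X+G$, with potential $U$. Let $\beta_w$ be the law of $X$ given $W=w$; its mean is $m(w)=w-\nabla U(w)$. The function
$$\Phi(w,\theta)=\log\int e^{\<\theta,x\>}(2\pi)^{-n/2}e^{-|w-x|^2/2}d\beta(x)$$
is uniformly concave in $w$ and convex in $\theta$, and $\Phi(\cdot,0)=-U$. So
$$\varphi(\theta)=\max_a\E[\Phi(W+a,\theta)-\Phi(W,0)]$$
is convex, nonnegative and differentiable. Given $\theta$, let $a$ be the maximizer. Let $\beta'_w\propto e^{\<\theta,x\>}\beta_{w+a}$, with mean $m'(w)$, and put
$$\Theta(w)=\nabla_w\Phi(w+a,\theta)-\nabla_w\Phi(w,0)=m'(w)-m(w)-a .$$
Both gradients have mean zero at $w=W$. Thus $\E\Theta(W)=0$ and $\nabla\varphi(\theta)=\E m'(W)=a$. Moreover
\begin{equation}\label{phistar}
\varphi^*(a)=\<\theta,a\>-\varphi(\theta)=\E H(\beta'_W|\beta_{W+a})+\E D_U(W+a,W).
\end{equation}
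Since $\nabla\Theta=\Cov\beta'_w-\Cov\beta_w$, the field $\Theta$ is $1$-Lipschitz. Write
$$\Theta=[m'(w)-m(w+a)]+[\nabla U(w)-\nabla U(w+a)].$$
Talagrand's inequality for $\beta_{w+a}$ and the bound $0\le\nabla^2U\le Id$ give $\E|\Theta|^2\le4\varphi^*(a)\le4\varphi(2\theta)$.

\emph{Step 2: comparison of $\varphi$ with $\Lambda$.} Let $X'$ have as law an exponential tilt $\nu$ of $\beta$, and put $H=H(\nu|\beta)$. Let $W+u(W)$ be the Brenier image of $W$ which has the law of $X'+G$. By the chain rule and \eqref{breg},
$$H=H'+\CC_W(u)+\E J(\nabla u),$$
where $H'$ is the conditional relative entropy given the sum. The entropy inequality and the concavity of $\Phi(\cdot,\theta)$ at $W+a$ give
$$\<\theta,\E X'\>\le H'+\E[\Phi(W+u,\theta)-\Phi(W+u,0)]\le H+\varphi(\theta)+\E\<\Theta,u\>.$$
Let $P_t$ be the semigroup of $\Delta-\nabla U\cdot\nabla$. Put $T=C\ell$ and $S=\int_0^T\nabla P_t\Theta\,dt$. As $U$ is convex, $\|S\|_{op}\le T$; also $\E|S|^2\le T\,\E|\Theta|^2$. The matrix $\nabla u$ is symmetric, and $\lambda-\log(1+\lambda)\ge c\min(\lambda^2,|\lambda|)$. Therefore
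$$\E\<\Theta-P_T\Theta,u\>=\E\tr(S\nabla u)\le CT\,\E J(\nabla u)+\E|S|^2/T.$$
By Theorem \ref{KLS}, $\|P_T\Theta\|_{L^2}\le R^{-1}\|\Theta\|_{L^2}$, while $\E|u|^2\le CR^2H$. Altogether $\<\theta,\E X'\>\le C\ell(H+\varphi(2\theta))$. Optimizing over $\nu$ gives $\Lambda(\theta/C\ell)\le\varphi(2\theta)$. In particular $\nabla\varphi$ is onto, and
$$\varphi^*(a)\le\chi(a):=\Lambda^*(C\ell a)\quad\text{for all }a.$$

\emph{Step 3: approximate translations.} Fix $a\neq0$ and a corresponding $\theta$. Let $F_w,F'_w$ be the Brenier maps from the Gaussian measure to $\beta_w,\beta'_w$. Put $X=F_W(\Gamma)$ and $X'=F'_W(\Gamma)$. By \eqref{phistar}, $H(X'|\beta)\le\varphi^*(a)$.

For matrices $0<A,B\le Id$ one has $J(BA^{-1}-Id)\ge\frac12|A-B|^2$, by strong convexity of $-\log\det$. We use this to compare maps with a common source, as in \cite{Ko}. Apply the equality case of \eqref{fibre} to $F_{w+a}\circ F_w^{-1}$, and \eqref{breg} to $F'_w\circ F_{w+a}^{-1}$. This gives $\E|\nabla F'_W-\nabla F_W|^2\le4\varphi^*(a)$. Moreover
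$$|\nabla\Theta(W)|^2\le4\tr\Cov(X'-X|W)\le4\,\E_\Gamma|\nabla F'_W-\nabla F_W|^2 .$$
Let $e=X'-X-a$, so that $\E_\Gamma e=\Theta(W)$, and let $\bar e$ be the average of $q$ independent copies of $e$. Apply Lemma \ref{tools}(b),(d) to $\sqrt q\,\bar e$ at level $p=\varphi^*(a)$, first in the variables $\Gamma$ and then in the variables $W$. We get $\E\Lambda^*(\sqrt q\,\bar e/C\ell^2)\le\varphi^*(a)$. For $q=\lceil C\ell^6\rceil$ this implies $\E\chi(\bar e)\le\chi(a)/2$.

\emph{Step 4: iteration.} Let $\bar X,\bar X'$ be the corresponding averages. For any independent $B$ we have $\bar X+B+a=\bar X'+(B-\bar e)$. By the chain rule and convexity of entropy,
$$h_{\bar X+B}(a)\le q\chi(a)+\E h_B(-\bar e).$$
Let $Q$ be the sum of $m=\lceil C\ell\rceil$ independent copies of $\bar X$ and one copy of $X$. Since $h_X(z)\le R^2|z|^2/2\le R^5\chi(z)$, iterating gives $h_Q\le(2q+2^{-m}R^5)\chi$. The other assertions are clear.
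\end{proof}

The second noise is strictly convex on average. Recall \cite{CK} that a centered regular law is the image of a log-concave probability $e^{-\psi}$ under $\nabla\psi$. We take $e^{-\psi}$ centered and call it the \emph{moment preimage}. If the given potential has Hessian between $m_1$ and $m_2$, then $\psi$ is smooth with Hessian between $1/m_2$ and $1/m_1$ (\cite[Proposition 4.4]{FM}, \cite[Section 2]{Mi}).

\begin{proposition}\label{N}
There is a centered regular $N$, with potential $U$ satisfying $\nabla^2U\ge Id$, such that $\xi=\nabla U(N)$ is centered and log-concave with $\|\Cov\xi\|_{op}\lx1$, and:
\begin{enumerate}
\item[(i)] if $\CC_N(u)\le p$, then $\|\E_Nu\|\lx1$;
\item[(ii)] if $N'$ is an independent copy, $u$ is a function of $N+N'$ and of parameters, and $\CC_{N+N'}(u)\le p$, then $\|\E_{N,N'}u\|\lx1$ and $\gamma(\E_{N,N'}[u\otimes\xi])\lx1$.
\end{enumerate}
\end{proposition}

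\begin{proof}
Let $Y\sim e^{-\psi}$ be the moment preimage of $Q$. The function $h(s)=h_Y(s\theta)$ satisfies
$$h'(s)=\E\<\theta,\nabla\psi(Y+s\theta)\>\le h(s)+\Lambda_Q(\theta),$$
so $h_Y\le2\Lambda_Q$. Let $V$ be the potential of $Q$. Letting $z\to0$ in Proposition \ref{Q} gives $\E(\partial_eV(Q))^2\lx1$ for unit vectors $e$. Realize $Y$ as $\nabla\psi^*(Q)$. By the Brascamp--Lieb inequality,
$$\Var\<Y,e\>\le\E\,\partial_{ee}\psi^*(Q)=\E[\<Y,e\>\partial_eV(Q)].$$
Hence $\|\Cov Y\|_{op}\lx1$. We let $N$ be the moment preimage of $Y+G$. Then $\xi$ has the law of $Y+G$, and $h_\xi\le2\Lambda_Q$.

(i) Fix $\theta$, and let $g(s)=\E D_{U^*}(\xi+s\theta,\xi)$ and $N_s=\nabla U^*(\xi+s\theta)$. Since $N_s$ is the gradient of a convex function of $\xi$, the pair $(N_s,N)$ minimizes $\E D_U$ among couplings with its marginals. So
$$sg'(s)-g(s)=\E D_U(N_s,N)\le H(N_s|N)=h_\xi(s\theta)\le s\,h_\xi(\theta),\qquad 0\le s\le1.$$
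Integrate $(g/s)'$ from $R^{-3}$ to $1$ and use $g(s)\le s^2|\theta|^2/2$. This gives $g(1)\le\Lambda(\ell^C\theta)$. By Young's inequality, $\<\theta,u\>\le D_U(N+u,N)+D_{U^*}(\xi+\theta,\xi)$. Integrating in $N$ and optimizing in $\theta$, we obtain $\E\Lambda^*(\ell^{-C}\E_Nu)\le p$.

(ii) Split $u=v+v'$ by Lemma \ref{split}(i). The first claim follows from (i). By exchangeability, $r=v'-u/2$ is centered given $N+N'$ and the parameters. Its conditional covariance is at most $2\,Id$, because $v'$ is then a difference of two vectors whose laws have curvature at least $2$. Also $\E|r|^2\le\E|v'|^2\le2p$. Hence $A=\E_{N,N'}[r\otimes\xi]$ satisfies $\|A\|_{op}\lx1$ and $\E|A|^2\lx p$. Finally
$$\E_{N,N'}[u\otimes\xi]=2\,\E_N[(\E_{N'}v')\otimes\xi]-2A,$$
and we conclude by (i) and Lemma \ref{tools}(c),(d).
\end{proof}

We shall differentiate averages over $N$ by the formula
\begin{equation}\label{score}
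\nabla_x\E\,g(x+\varepsilon N)=\varepsilon^{-1}\E[g(x+\varepsilon N)\otimes\xi].
\end{equation}

\subsection{Displacements of small cost}
We show that, for a suitable noise, a displacement of small cost has a small mean, however irregular it is. We begin with linear displacements.

\begin{lemma}\label{linear}
Let $Q'$ be an independent copy of $Q$. If the matrix $A$ depends only on parameters and $\gamma(A)\le\ell^{-C}$, then $\CC_{Q+Q'}(A(Q+Q'))\lx p$.
\end{lemma}

\begin{proof}
Put $B=2A$ and $F(s)=\CC_{Q+Q'}(sB(Q+Q'))$. Use \eqref{fibre} with $v(x)=sB(w-x)$: it moves $Q$ by $sBQ'$ and $Q'$ by $sBQ$. For almost every $s\in[-1,1]$ we get
$$F(s)\le2\,\E h_Q(sBQ')+\E J(-sB).$$
The first term is at most $2p$, by Proposition \ref{Q} and Lemma \ref{tools}(b). If $\lambda_i$ are the complex eigenvalues of $B$, Weyl's inequality gives
$$\int_{-1}^1J(-sB)\,ds=-\sum_i\int_0^1\log|1-s^2\lambda_i^2|\,ds\le C\sum_i\min(|\lambda_i|^2,1)\le C\log\det(Id+B^TB).$$
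For a Gaussian input, Gaussian noise minimizes the information at given covariance. Hence
$$p\ge\E h_Q(BG)\ge I(G;Q+BG\,|\,B)\ge\ell^{-C}\,\E\log\det(Id+B^TB).$$
So $\int_{-1}^1F\lx p$. Since $F$ is nonnegative and increases on $[0,1]$, we get $F(1/2)\lx p$.
\end{proof}

\begin{lemma}\label{block}
There is a centered regular $S$, having an independent summand of law $\beta$, with $\|\Cov S\|_{op}\lx1$ and curvature at least $R^{-C}$, such that
$$\CC_S(v)\le p\quad\Longrightarrow\quad\|\E_Sv\|\lx1+\|v-\E_Sv\| .$$
\end{lemma}

\begin{proof}
Let $k=\lceil10\ell\rceil$ and $m=\lceil C_1\ell\rceil$, with $C_1$ chosen below. With independent copies of $Q$ and $N$, set $b_0\sim\beta$, $b_j=2^{-j}Q_j$ for $j\ge1$, and
$$T=2^{-m}(Q+Q'),\qquad B=\sum_{j=0}^mb_j+T,\qquad S=B+\sum_{j=0}^{k+1}2^{-j}N_j .$$
Put $g=1+\|v-\E_Sv\|$.

\emph{Step 1: smoothing.} Remove $N_0,N_1,\dots,N_{k+1}$ in this order. At each stage, split the current displacement by Lemma \ref{split}(i) and average both parts over the removed variable. The part given to $2^{-j}N_j$ becomes a function $u_j$ of $B+\sum_{i>j}2^{-i}N_i$, and $\|u_j\|\lx2^{-j}$ by Proposition \ref{N}(i). Let $\E'$ denote integration in all the $N_j$. We end up with $\CC_B(y-r)\le p$, where
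$$y=\E'\Big[v-\sum_{j<k}u_j\Big],\qquad r=\E'[u_k+u_{k+1}].$$
The potential of $B$ has Hessian at most $R^2$, so $\CC_B(r)\le R^6p\|r\|^2\le p$. By convexity, $\CC_B(y/2)\le p$.

Now use \eqref{score}, in the variable $N_0$ for $v-\E_Sv$ and in $N_{j+1}$ for $u_j$. Lemma \ref{tools}(c) gives $\gamma(\nabla y)\lx g$. Differentiating once more in the next variable, and using Bessel's inequality, gives $\|\nabla^2y\|_{L^2}\le R^Cg\sqrt p$. This $C$ does not depend on $C_1$.

\emph{Step 2: the fluctuation has small cost.} Let $e=-(y-\E_By)/\lambda$ with $\lambda=\ell^{C_2}g$. We claim that $\CC_B(e)\lx p$ if $C_2$ is large. Let $e_j$ be the average of $e$ over $b_{j+1},\dots,b_m,T$. Put $e_{-1}=0$ and $d_j=e_j-e_{j-1}$. Apply Lemma \ref{split}(ii) successively, leaving $b_0$ fixed and translating $b_j$ by $d_{j-1}$:
$$\CC_B(e)\le\sum_{j=1}^m\E h_Q(2^jd_{j-1})+\CC_T(e-e_{m-1}).$$
By Lemma \ref{tools}(b), $\|d_j\|\lx2^{-j}\ell^{-C_2}$. So each term of the sum is at most $p$, by Proposition \ref{Q}. Next write
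$$e-e_{m-1}=d_m+AT+r',\qquad A=\E_T\nabla e .$$
As before $\CC_T(3d_m)\le p$, and $\CC_T(3AT)\lx p$ by Lemma \ref{linear}. Two applications of the Poincar\'e inequality in $T$ give $\|r'\|_{L^2}\lx4^{-m}\|\nabla^2e\|_{L^2}$. The potential of $T$ has Hessian at most $4^mR^2$, so $\CC_T(3r')\le4^{-m}R^Cp\le p$ for large $C_1$. The claim follows by convexity.

\emph{Step 3.} We have $\E_By/(3\lambda)=\frac23\cdot\frac y{2\lambda}+\frac13e$. Hence $\E h_B(\E_By/3\lambda)\lx p$. Since $h_B\ge\Lambda_B^*\ge\Lambda^*(\ell^{-C}\cdot)$, this gives $\|\E_By\|\lx g$. Finally $\|\E_Sv-\E_By\|\le\sum_j\|u_j\|\lx1$.
\end{proof}

\begin{proposition}\label{flat}
There is a regular $W$, having an independent summand of law $\beta$, such that $\CC_W(z)\le p$ implies $\|\E_Wz\|\lx1$.
\end{proposition}

\begin{proof}
Take $W=S+\Xi_1+\dots+\Xi_m$, where $\Xi_i=M(N_i+N_i')$ with new copies of $N$, $m=\lceil C\ell\rceil$, and $M\ge1$ is chosen below. Starting from $v_0=z$, split off $\Xi_1,\Xi_2,\dots$ by Lemma \ref{split}(i), this time without averaging. Thus $v_k=v_{k+1}+u_{k+1}$, where $v_k$ is a function of $S+\sum_{i>k}\Xi_i$ and of $\Xi_1,\dots,\Xi_k$. Moreover $\CC_{\Xi_i}(u_i)\le p$ and $\CC_S(v_m)\le p$.

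Let $\E_k$ denote integration in all $N_i,N'_i$ with $i>k$, and put $y_k=\E_kv_k$. By \eqref{score},
$$\nabla_Sy_k=M^{-1}\E_k\big[(y_{k+1}+u_{k+1})\otimes\xi_{k+1}\big].$$
Lemma \ref{tools}(b),(c) and Proposition \ref{N}(ii) give $\|y_k-\E_Sy_k\|\lx1+\|y_{k+1}\|/M$.

On the other hand $\CC_S(\E_kv_m)\le p$, and $\|y_k-\E_kv_m\|\le\sum_{i>k}\|\E_ku_i\|\lx M$. Lemma \ref{block}, applied to $\E_kv_m$, now yields
$$\|y_k\|\le\ell^{C_3}\big(M+\|y_{k+1}\|/M\big),$$
with $C_3$ independent of $M$. Choose $M=2\ell^{C_3}$. The curvature of $S$ gives $\|y_m\|=\|v_m\|\le R^C$. Hence $\|y_0\|\lx1+2^{-m}R^C\lx1$, and $\E_Wz=\E_Sy_0$.
\end{proof}

\subsection{End of the proof}
Let $\eta=e^{-U}$ be the law of $W$. It has the form $\rho*\eta'$. The measures
$$P_0=\nu\otimes\eta,\qquad P_1=\rho\otimes(\nu*\eta')$$
have entropy at most $p$ relative to $\rho\otimes\eta$, and they give the same law to $x+w$. Conditionally on $x+w$, couple them by the Brenier map. The interpolation has the form $(X_s,W_s)=(X_0+sd,W_0-sd)$; call its law $P_s$. The conditional laws of $\rho\otimes\eta$ are log-concave. So \eqref{DC} and the chain rule give
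$$H(P_s|\rho\otimes\eta)\le p,\qquad\E|d|^2\le8R^2p,\qquad\E[U(W_0)+U(W_1)-2U(W_{1/2})]\le2p .$$

Fix $s$ and let $\sigma=\min(s,1-s)$. Since $U$ is convex along the segment, the last bound also holds for $\Delta=U(W_s+\sigma d)+U(W_s-\sigma d)-2U(W_s)$. Apply the inequality following \eqref{breg} conditionally on $X_s$. It provides $\tilde W\sim\eta$, independent of $X_s$, with $\E D_U(W_s,\tilde W)\le p$. Put $z_\pm=W_s\pm\sigma d-\tilde W$. Then
$$D_U(\tilde W+z_+,\tilde W)+D_U(\tilde W+z_-,\tilde W)=\Delta+2D_U(W_s,\tilde W),$$
and both terms on the left are nonnegative. So each of the two displacements $\E[z_\pm|\tilde W,X_s]/4$ has cost at most $p$, with $X_s$ as a parameter. Proposition \ref{flat} gives $\|\E[z_\pm|X_s]\|\lx1$. As $\|\nabla f(X_s)\|_*\le1$ and $z_+-z_-=2\sigma d$, we obtain
$$|\E\<\nabla f(X_s),d\>|\lx p/\sigma .$$
By Cauchy--Schwarz the same quantity is at most $4R^2p$. Integrating the smaller of the two bounds over $s\in[0,1]$ gives $|\E f(X_1)-\E f(X_0)|\lx p$. Since $X_0\sim\nu$ and $X_1\sim\rho$, the proof is complete. \qed

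By \eqref{borell} and Kantorovich duality, Theorem \ref{curv} implies, for $p\ge2$ and all $\nu$,
\begin{equation}\label{curvW}
\WW_{Z_p(\rho)+R^{-1}\sqrt pB_2}(\nu,\rho)\le(\log R)^C\big(1+H(\nu|\rho)/p\big).
\end{equation}

\section{Proof of Theorem \ref{main}(1)}

Let $K$ be the smallest constant, at least $1$, for which Lemma \ref{equiv}(a) holds for all compactly supported log-concave measures in dimension at most $n$. It suffices to bound $K$, since Lemma \ref{equiv}(b) passes to the limit from restrictions to large balls. For $q=\max(p,n)$, a net argument gives $(\E|X-\E X|_{Z_q}^q)^{1/q}\le10$. So the constant at level $p$ is at most $C\max(1,n/p)$. In particular $K$ is finite, and we may assume that $n$ is large and $2\le p\le n$.

Throughout this section $\mu$ is isotropic and compactly supported, in dimension at most $n$. We write $Z_p=Z_p(\mu)$ and $L=C\log^2n$.

\subsection{Several lemmas}
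We use Eldan's localization \cite{El}; see \cite{KL} for the facts recalled here. Let $X\sim\mu$ and $Y_s=sX+W_s$, where $W$ is now an independent Brownian motion. Given $(Y_r)_{r\le s}$, the law of $X$ is proportional to $e^{\<Y_s,x\>-s|x|^2/2}\mu$. Denote its mean by $a_s=a(s,Y_s)$ and its covariance by $A_s=\nabla_ya(s,Y_s)$. Then $A_s\le Id/s$, and for a Brownian motion $B$,
$$dY_s=a_s\,ds+dB_s,\qquad da_s=A_s\,dB_s .$$
Let $\tau$ be the minimum of $1$ and the first time when the spectrum of $A_s$ leaves $(\frac12,2)$. Parts (ii) and (iii) below follow the martingale comparisons of \cite{EL,BK}.

\begin{lemma}\label{loc}
\begin{enumerate}
\item[(i)] $\P(\tau\le s)\le2ne^{-c/s}$.
\item[(ii)] If $W$ is independent of $(\omega,X)$, then
$$\E|\E[X|\omega]|^2\le C\log^2n\;I(\omega;X)+n^{-10},\qquad I(\omega;Y_t)\le tL\,(I(\omega;X)+1).$$
\item[(iii)] For a finite $T\subset B_2$, $\ \E\max_{\theta\in T}\<\theta,G\>\le C\log n\,\big(1+\E\max_{\theta\in T}\<\theta,X\>\big)$.
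\end{enumerate}
\end{lemma}

\begin{proof}
(i) One has $dA=\sum_iH_i\,dB^i-A^2ds$, where the $H_i$ are the slices of the third central moment. Before time $\tau$, Theorem \ref{KLS} applied to quadratic forms gives $\sum_iH_i^2\le C\,Id$. Apply the matrix Azuma inequality to the stopped martingale.

(ii) Let $t_0=\log^{-2}n$. In $X-a_s=\int_s^\infty A_r\,dB_r$, replace $A_r$ by $0$ for $\tau\le r\le t_0$. By (i) the error has second moment at most $n^{-20}$. Given the past at time $s$, the new integral is subgaussian with variance parameter $C/t_0$. The entropy inequality gives
$$\E\big|\E[X|\omega,(Y_r)_{r\le s}]-a_s\big|^2\le Ct_0^{-1}I(\omega;X)+n^{-10}.$$
Take $s=0$ for the first claim. For the second, $I(\omega;Y_t)$ is half the integral of the left side over $[0,t]$.

(iii) Replace $A_r$ by $Id$ after time $\tau$. Then $a_{t_0}$ is within $1$ in $L^2$ of a stochastic integral whose integrand is at least $Id/2$. By It\^o's formula this integral dominates $B_{t_0}/2$ in convex order, while $X$ dominates $a_{t_0}$.
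\end{proof}

\begin{lemma}\label{nets}
In the Euclidean metric, $Z_p$ has an $L\sqrt p$-net and its polar $Z_p^\circ$ has an $L/\sqrt p$-net, each with at most $e^p$ points.
\end{lemma}

\begin{proof}
By Sudakov's minoration it suffices to bound the Gaussian width of subsets with at most $e^p$ points, by $Cp\log^2n$ and $C\log n$ respectively. For $Z_p^\circ$ this is Lemma \ref{loc}(iii), since then $\E\max\<\theta,X\>\le C$.

For $Z_p$ we use an inequality of Zhang. For a finitely valued random vector $\theta$, let $M_\nu(\theta,h)$ be the supremum of $\E\<\theta,X\>$ over couplings with $X\sim\nu$ and $I(\theta;X)\le h$. By \cite[Proposition 2.2]{Zh}, for $h\in[0,\infty]$ and $b>0$,
\begin{equation}\label{zhang}
M_\nu(\theta,h+b)\le M_\nu(\theta,b)+\big(1+H(\nu|\mu)/b\big)M_\mu(\theta,h).
\end{equation}
Fix $\nu$ with $H(\nu|\mu)\le p$. Let $\psi(h)$ be the supremum of $M_\nu(\theta,h)$ over finitely valued conditional expectations $\theta$ of $G$ with $\E|\theta|^2\le2h$. We claim that $\psi(p)\le Cp\log^2n$.

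Take such a $\theta$, with $n^{-4}\le h\le p$. Lemma \ref{loc}(ii) gives $M_\mu(\theta,h/2)\le Ch\log n$. By \eqref{zhang},
$$M_\nu(\theta,h)\le M_\nu(\theta,h/2)+Cp\log n.$$
In a coupling almost attaining $M_\nu(\theta,h/2)$, let $\theta'$ be the conditional expectation of $\theta$ given a fine finite partition for $X$. Then $M_\nu(\theta,h/2)\le M_\nu(\theta',\infty)+1$ and $I(\theta;\theta')\le h/2$. Thus $\theta'$ is again a conditional expectation of $G$, with $\E|\theta'|^2\le h$. By data processing, $M_\mu(\theta',\infty)\le M_\mu(\theta,h/2)$. A second use of \eqref{zhang} gives
$$M_\nu(\theta',\infty)\le M_\nu(\theta',h/2)+Cp\log n.$$
Hence $\psi(h)\le\psi(h/2)+Cp\log n$. For $h\le n^{-3}$ we have $\psi(h)\le Cp$: indeed $\E_\nu|X|^2\le Cn^3$ for the measures $\nu$ used below, and we only need the claim for those. Iterating proves the claim.

By duality, each point of $Z_p$ is $\int xg\,d\mu$ with $\|g\|_{p/(p-1)}\le1$. It is therefore the difference of the means of the two densities $1+g_\pm-\int g_\pm d\mu$, whose $L^{p/(p-1)}$ norms are at most $2$. Such densities, and their mixtures, have entropy at most $p$ and second moment at most $Cp^2n$. So it suffices to consider means $z_j$ of at most $e^p$ such laws $\nu_j$. Let $j$ be the random index maximizing $\<z_j,G\>$, let $\theta=\E[G|j]$, and draw $X$ from $\nu_j$. With $\nu$ the law of $X$, the width equals $\E\<\theta,X\>\le\psi(p)$.
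\end{proof}

\begin{lemma}\label{eucl}
Let $X^0,X'\sim\mu$ and $X$ be defined on one space. Suppose that $X-X'\in D(Z_p+\sqrt pB_2)$ on an event $\mathcal A$, where $D\ge1$. Then
$$\E|X-X'|1_{\mathcal A}\le CDL\sqrt p+\E|X-X^0| .$$
The same holds if, instead of isotropy, $\frac12Id\le\Cov\mu\le2\,Id$.
\end{lemma}

\begin{proof}
On $\mathcal A$, let $u$ be the direction of the point nearest to $X-X'$ in the net of $DZ_p$. Put $u=0$ elsewhere. Then $|X-X'|1_{\mathcal A}\le\<u,X-X'\>+CDL\sqrt p$. Since $u$ takes at most $e^p+1$ values, Lemma \ref{loc}(ii) gives $\E\<u,X^0-X'\>\le CL\sqrt p$. The last assertion follows by an affine change of variables.
\end{proof}

Let $\delta=1/L$. Let $\FF$ be the class of $C^{1,1}$ functions with
$$\|\nabla f\|_{\mu,p}\le1,\qquad|\nabla f|\le L/\sqrt p,\qquad\|\nabla^2f\|_{op}\le L^2/p .$$
Write $\tilde f=f*\gamma_{3\delta^2}$, where $\gamma_s$ is the centered Gaussian law of covariance $s\,Id$.

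\begin{lemma}\label{smooth}
If $H(\nu|\mu)\le Cp$, then $\WW_{Z_p}(\nu,\mu)\le C+C\sup_{f\in\FF}\int\tilde f\,d(\nu-\mu)$.
\end{lemma}

\begin{proof}
Let $Z=Z_p+\delta\sqrt pB_2$, and call the supremum $D$. The Lasry--Lions regularization \cite{LL} at scale $p/L^2$ turns a function which is $1$-Lipschitz for $|\cdot|_Z$ into an element of $\FF$, and changes it by at most $C$. So there is a coupling $(Y_0,Y_1)$ of $\mu*\gamma_{3\delta^2}=e^{-U}$ and $\nu*\gamma_{3\delta^2}$ with $\E|Y_1-Y_0|_Z\le C+D$. By \eqref{DC} we may also require $\E\Delta\le Cp$, where $\Delta=U(Y_0)+U(Y_1)-2U(\frac{Y_0+Y_1}2)$.

Up to a constant, $U(y)$ is the minimum over $\rho$ of $H(\rho|\mu)+\int|y-x|^2d\rho/(6\delta^2)$. It is attained at the conditional law $\mu^y$ of $X$ given the sum $y$. Couple $\mu^{Y_0}$ and $\mu^{Y_1}$ by the Brenier map, and test this minimum on their midpoint. By \eqref{DC},
$$\E|(X_1-X_0)-(Y_1-Y_0)|^2\le C\delta^2\E\Delta.$$
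By Talagrand's inequality, moving $\mu^{Y_1}$ to the corresponding conditional law for $\nu$ has mean square cost at most $C\delta^2p$. Hence we have a coupling of $X\sim\nu$ and $X'\sim\mu$ with $\E|X-X'|_Z\le C+D$.

Let $g$ be smooth and $1$-Lipschitz for $|\cdot|_{Z_p}$. Then $g(X)-g(X')=\<\theta,X-X'\>$ with $\theta\in Z_p^\circ$. Let $\bar\theta$ be the nearest point in the net of $Z_p^\circ$. By \eqref{borell}, a union bound and the entropy inequality, $\E\<\bar\theta,X-X'\>\le C$. Finally $\<\theta-\bar\theta,X-X'\>\le3|X-X'|_Z$.
\end{proof}

Now let $R\ge L$ and $t=R^{-40}$. Write $\mu_y\propto e^{\<y,x\>-t|x|^2/2}\mu$, and let $\Pi$ be the joint law of $(X,Y_t)$. The next lemma says that, when tested on $\nabla\tilde f$, the short vectors of $Z_p(\mu_y)$ behave like vectors of $Z_p$. Put
$$F(\theta,y)=\sup\{\<\theta,z\>:\ z\in Z_p(\mu_y),\ |z|\le2R^2\sqrt p\}.$$

\begin{lemma}\label{dec}
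Let the law of $(X,Y)$ have entropy at most $Cp$ relative to $\Pi$. Suppose that $X$ can be coupled with $X^0\sim\mu$ so that $|X-X^0|\le R^2\sqrt p$. Then $\E F(\nabla\tilde f(X),Y)\le C$ for all $f\in\FF$.
\end{lemma}

\begin{proof}
Take $(X,X^0)$, a Brownian motion $W$ and $G$, all three independent. Put $Y^0_s=sX^0+W_s$, with driving Brownian motion $B$. Apply Talagrand's Gaussian inequality given $X$. It realizes $Y$, conditionally independent of the other variables given $(X,W_t)$, with $\E|Y-tX-W_t|^2\le Ctp$. Thus $\E|Y-Y^0_t|^2\le Ctp$.

Let $T=\delta^{-2}$, $\zeta=Y^0_T/T$ and $\lambda=X-X^0+\delta G$. Then $I_0:=I(\lambda;B)\le I(\lambda;X^0)\le R^6p$. The field $\theta=\nabla f*\gamma_{\delta^2}$ takes values in $Z_p^\circ$, and
$$|\nabla\theta|\le L^2/\sqrt p,\qquad\|\nabla\theta\|_{op}\le L^2/p,\qquad\nabla\tilde f(X)=\E[\theta(\zeta+\lambda)|X].$$
By the Gaussian Poincar\'e inequality, conditioning also on $W_t$ changes the last expectation by at most $\sqrt{t/p}$ in $L^2$. Since $F(\cdot,y)$ is convex and $2R^2\sqrt p$-Lipschitz, it suffices to bound $\E F(\theta(\zeta+\lambda),Y)$.

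\emph{Step 1: resampling the beginning of the path.} Let $t_1=R^{-20}$. Let $B^+$ denote the increments of $B$ after $t_1$, and let $\tilde B$ be a new Brownian motion. On $[0,t_1]$ put
$$B^\alpha=B\cos\alpha+\tilde B\sin\alpha,\qquad\dot B^\alpha=\partial_\alpha B^\alpha.$$
These are two independent Brownian motions. Let $\zeta_\alpha$ be the value of $\zeta$ when the equation for $Y^0$ is driven by $(B^\alpha,B^+)$. Then
$$\partial_\alpha\zeta_\alpha=T^{-1}\int_0^{t_1}\mathcal J_s\,d\dot B^\alpha_s,\qquad\|\mathcal J_s\|_{op}\le\exp\int_s^T\|A_r\|_{op}\,dr\le CT/\tau ,$$
where $\mathcal J_s$ is the Jacobian of the flow from $s$ to $T$ along this path. So $\partial_\alpha\zeta_\alpha=\Sigma\,\Gamma$, where $\Sigma$ is a function of $(B^\alpha,B^+)$ and $\Gamma$ is standard Gaussian and independent of this pair. By Lemma \ref{loc}(i), $\E\|\Sigma\|_{op}^2\le t_1L$.

Given $(\lambda,B^\alpha,B^+)$, the law of $\Gamma$ has mean relative entropy at most $I_0$. So $\Gamma$ is within $\sqrt{2I_0}$ in $L^2$ of a Gaussian vector independent of these three variables. Put $\tilde\theta=\theta(\zeta_{\pi/2}+\lambda)$. Integrating in $\alpha$,
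$$\E|\theta(\zeta+\lambda)-\tilde\theta|\le C\sqrt{t_1L}\,\Big(\frac{L^2}{\sqrt p}+\frac{L^2}p\sqrt{I_0}\Big)\le\frac C{R^2\sqrt p}.$$
It remains to bound $\E F(\tilde\theta,Y)\le\E\|\tilde\theta\|_{\mu_Y,p}$.

\emph{Step 2: $\tilde\theta$ is almost independent of $Y^0_t$.} Since $B^+$ is independent of $Y^0_{t_1}$, we have $I(\lambda,B^+;Y^0_{t_1})\le I_0$. The vector $Y^0_{t_1}/t_1$ is log-concave with covariance $(1+1/t_1)Id$. One obtains $Y_t^0/t$ from it by adding a Gaussian vector of variance $1/t-1/t_1$, independent of $(Y^0_{t_1},\lambda,B^+)$. Lemma \ref{loc}(ii), which does not need compact support, gives
$$I(\tilde\theta;Y^0_t)\le I(\lambda,B^+;Y_t^0)\le C(t/t_1)L(I_0+1)\le p .$$

\emph{Step 3.} The function $y\mapsto\log\int e^{\<y,x\>-t|x|^2/2}d\mu$ is convex with Hessian at most $1/t$. Writing $y\pm\eta$ as the midpoint of $2y-y^0$ and $y^0\pm2\eta$, we get
$$\Psi_{\mu_y}(\eta)\le\tfrac12\Psi_{\mu_{y^0}}(2\eta)+|y-y^0|^2/t .$$
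For fixed $\eta$, Cauchy--Schwarz gives $\E\exp(\frac12\Psi_{\mu_{Y^0_t}}(2\eta))\le\exp(\frac12\Psi_\mu(2\eta))$. Take $\eta=cp\tilde\theta$. The entropy inequality, Step 2 and \eqref{borell} give $\E\Psi_{\mu_Y}(cp\tilde\theta)\le Cp$. By \eqref{borell} again, $\E\|\tilde\theta\|_{\mu_Y,p}\le C$.
\end{proof}

\subsection{Measures at short Euclidean distance}

\begin{proposition}\label{near}
Let $0<\varepsilon<1$, $n\ge n_0(\varepsilon)$ and $R\ge L$. Let $\nu\le e^{3p}\mu$. Suppose that $\P(|X-X^0|>R\sqrt p)\le\varepsilon$ for some coupling of $X\sim\nu$ and $X^0\sim\mu$. Then
$$\WW_{Z_p}(\nu,\mu)\le C_\varepsilon(\log R)^C+C\sqrt\varepsilon K.$$
\end{proposition}

\begin{proof}
By Lemma \ref{equiv}(b), a $\mu$-centered function which is $1$-Lipschitz for $|\cdot|_{Z_p}$ has $L^2$ norm at most $CK$ under any law bounded by $e^{4p}\mu$. So an event of probability $C\varepsilon$ contributes at most $C\sqrt\varepsilon K$ to its integral. At this price we replace $X$ by $X^0$ on the exceptional event. We now have $|X-X^0|\le R\sqrt p$ and $\nu\le e^{4p}\mu$.

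Let $Y=tX^0+\sqrt t\,G$. The law of $(X,Y)$ has entropy at most $H(\nu|\mu)+tR^2p\le5p$ relative to $\Pi$, and $X^0$ has law $\mu_Y$ given $Y$. Given $Y$, couple $X$ with $X'\sim\mu_Y$, almost optimally for the body $Z_Y=Z_p(\mu_Y)+\sqrt{tp}\,B_2$ and so that \eqref{DC} holds. Put $d=X-X'$.

By Lemma \ref{loc}(i), $\frac12Id\le\Cov\mu_Y\le2\,Id$ with probability at least $1-\varepsilon$. On that event \eqref{curvW} applies to $\mu_Y$, with $t^{-1/2}$ in place of $R$. Use Markov's inequality, then Lemma \ref{eucl} given $Y$, then Markov's inequality again. With $D=C_\varepsilon(\log R)^C$, we obtain an event $\mathcal A$ of probability at least $1-3\varepsilon$ on which
$$d\in DZ_Y,\qquad|d|\le C_\varepsilon(DL+R)\sqrt p\le R^2\sqrt p .$$

Let $X_s=X'+sd\,1_{\mathcal A}$. By \eqref{DC}, the law of $(X_s,Y)$ has entropy at most $5p+2\log2$ relative to $\Pi$; the second term pays for the splitting along $\mathcal A$. So Lemma \ref{dec} applies to it. For $f\in\FF$,
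$$\E[\tilde f(X)-\tilde f(X')]\le C\sqrt\varepsilon K+D\int_0^1\big(\E F(\nabla\tilde f(X_s),Y)+L\sqrt t\,\big)\,ds\le C\sqrt\varepsilon K+CD .$$
Lemma \ref{smooth} concludes.
\end{proof}

\subsection{End of the proof}
Let $f$ be centered and $1$-Lipschitz for $|\cdot|_{Z_p}$, and suppose that $A=\{f>r\}$ has measure larger than $e^{-p}$. We bound $r$.

By Lemma \ref{equiv}(c), there is a coupling of $X\sim\mu(\cdot|A)$ and $X^0\sim\mu$ such that $X-X^0\in CKZ_p$ with probability at least $1/2$. On that event, Lemma \ref{nets} gives $|X-X^0-b_\omega|\le CKL\sqrt p$, where $1\le\omega\le e^p$ and the points $b_j$ are fixed. Off that event put $\omega=0$.

We have $I(\omega;X^0)\le p+1$. By Lemma \ref{equiv}(c) given $\omega$, there is $X''\sim\mu$, independent of $\omega$, with $\E|X^0-X''|_{Z_p}\le CK$. By Lemma \ref{eucl} and Markov's inequality,
$$\P\big(|X^0-X''|>R\sqrt p/2\big)\le\varepsilon/10,\qquad R=C_\varepsilon KL .$$
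The indices $j\neq0$ with $\P(\omega=j)<e^{-p}/4$ carry mass at most $1/4$. Those for which the last event has conditional probability above $\varepsilon$ carry mass at most $1/10$. Fix $j\ne0$ of neither kind, and let $\nu$ be the law of $X$ given $\omega=j$. It is carried by $A$, and $\nu\le e^{3p}\mu$.

Let $P$ be the orthogonal projection on $b_j^\perp$. Proposition \ref{near} applies to the images of $\nu$ and $\mu$ under $P$, and $Z_p(P\mu)=PZ_p$. Lifting the resulting coupling, we find $X\sim\nu$ and $X'\sim\mu$ with
$$X-X'=z+\alpha e,\qquad\E|z|_{Z_p}\le D':=C_\varepsilon(\log R)^C+C\sqrt\varepsilon K ,$$
where $e=b_j/|b_j|_{Z_p}$ and $\alpha$ is a random scalar. (If $b_j=0$ the last term is absent.) Choose $\theta\in Z_p^\circ$ with $\<\theta,e\>=1$. By \eqref{borell} and the entropy inequality,
$$\E|\alpha|\le\E|\<\theta,X\>|+\E|\<\theta,X'\>|+D'\le C+D'.$$
Hence $r\le\E[f(X)-f(X')]\le C+2D'$. By the definition of $K$,
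$$K\le C_\varepsilon\big(\log(C_\varepsilon KL)\big)^C+C\sqrt\varepsilon K .$$
Fix $\varepsilon$ with $C\sqrt\varepsilon\le1/2$. Since $K$ is finite and $L=C\log^2n$, we conclude that $K\le C(\log\log n)^C$. \qed

\section{Some further remarks}

\subsection{Where the dimension enters}
Section 3 is dimension free. In Section 4 the dimension enters only through $L$, which governs the time during which localization preserves the covariance and the radius of the nets in Lemma \ref{nets}. Some dependence on $n$ is unavoidable there. For the exponential product, $Z_p$ contains $cpB_1^n$, so for $n\gg e^p$ it has no net of $e^p$ points with radius much smaller than $p$. The gain comes from the fact that Theorem \ref{curv} pays only a power of $\log L$ for a power of $L$.

\subsection{What remains}
A bound independent of $R$ in Theorem \ref{curv} would prove the conjecture, by letting $R\to\infty$. Logarithms are lost both in Proposition \ref{flat} and in the integration of $1/\sigma$ near the ends of the interpolation. We do not know how to remove them.

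\end{document}
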